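# Limit points of $F$-jumping numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schwede proved that the $F$-jumping numbers of $\tau(R;\Delta,\mathfrak a^t)$ have no limit points when $R$ is normal and essentially of finite type over an $F$-finite field and $K_R+\Delta$ is $\mathbb R$-Cartier. We prove a generalization with no hypothesis on $K_R+\Delta$. If the non-$\mathbb R$-Cartier locus meets $V(\mathfrak a)$ in dimension at most $z$, then the $(z+1)$-st derived set of the set of $F$-jumping numbers is empty. This bound is optimal for every $z$ and every $p$. In particular, $F$-jumping numbers can accumulate on a normal threefold. We also show that Schwede's theorem fails for $\mathbb F_p[[x,u,v]]$.

## 1. Introduction

Let $R$ be an $F$-finite normal domain of characteristic $p>0$, let $\Delta\ge0$ be an $\mathbb R$-divisor on $X=\operatorname{Spec}R$, and let $\mathfrak a\neq0$ be an ideal. Write $\tau_t=\tau(R;\Delta,\mathfrak a^t)$ for the big test ideal. Let $J$ be the set of *$F$-jumping numbers*, that is, those $t>0$ with $\tau_{t-\varepsilon}\ne\tau_t$ for all small $\varepsilon>0$. Put $J^{(0)}=J$, and let $J^{(i+1)}$ be the set of limit points of $J^{(i)}$ in $\mathbb R$. We call $J$ *discrete* if $J^{(1)}=\emptyset$.

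### Previous results

Following [BMS1] and [BSTZ], discreteness has been proved in these cases.

1. $R$ is essentially of finite type over an $F$-finite field and $K_X+\Delta$ is $\mathbb R$-Cartier (Schwede [S1, Theorem 3.5]).
2. $R$ is any $F$-finite normal domain and $K_X+\Delta$ is $\mathbb Q$-Cartier (Schwede–Tucker [ST]). Here $J\subset\mathbb Q$.
3. $X$ is a variety, $\Delta$ is a $\mathbb Q$-divisor, and the anticanonical algebra of $(X,\Delta)$ is finitely generated outside finitely many points (Graf–Schwede [GS, Theorem A], extending [CEMS]).

Whether $J$ is discrete and rational on an arbitrary normal ring was asked in [BSTZ, Question 6.2]. Ajit [Aj] recently showed that rationality can fail. In characteristic zero, Hacon and Urbinati [HU] constructed a fourfold on which the jumping numbers of de Fernex–Hacon multiplier ideals accumulate. To my knowledge, discreteness for test ideals has remained open.

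### New results

Call an open set $U\subseteq X$ *good* if one of the following holds:

- (a) $(K_X+\Delta)|_U$ is $\mathbb R$-Cartier;
- (b) the $\mathcal O_U$-algebra $\bigoplus_{m\ge0}\mathcal O_U(\lfloor -m(K_X+\Delta)\rfloor)$ is finitely generated.

Let $Z$ be the complement of the union of all good open sets. It is closed and lies in the singular locus of $X$.

**Theorem A.** *Let $R$ be a normal domain essentially of finite type over an $F$-finite field, $\Delta\geq 0$ any $\mathbb R$-divisor, and $\mathfrak a\ne0$ any ideal. Let $z\ge0$ be an integer with $\dim(Z\cap V(\mathfrak a))\le z$. Then $J^{(z)}$ meets every bounded interval in a finite set. Equivalently, $J^{(z+1)}=\emptyset$.*

The case $z=0$ contains results 1 and 3. It also gives discreteness for $Z$ of any dimension, provided that $Z\cap V(\mathfrak a)$ consists of finitely many closed points. Since $Z$ has codimension at least two, we always have $J^{(d-1)}=\emptyset$ when $d=\dim R\ge2$.

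The bound in Theorem A is optimal, even for $\Delta=0$.

**Theorem B.** *Let $k$ be an algebraically closed field of characteristic $p>0$ and let $z\ge1$. There are a normal domain $R$ of finite type over $k$ and an ideal $\mathfrak a$ with $z$ generators such that:*

- *$\dim R=3z$, and $R$ is $\mathbb Q$-Gorenstein outside a closed set of dimension $z$;*
- *the $F$-jumping numbers of $\tau(R;\mathfrak a^t)$ satisfy $\frac z{z+1}\in J^{(z)}$.*

*In particular, the $F$-jumping numbers of a principal ideal on a normal threefold can have a limit point.*

This answers the discreteness question of [BSTZ] negatively, in the smallest possible dimension. The threefold is numerically Gorenstein (Remark 4.4). In characteristic zero that condition forces discreteness [BdFFU], so the mechanism differs from that of [HU].

Finally, results 1 and 2 have no common generalization. The finite type hypothesis in Theorem A is needed even for regular rings.

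**Theorem C.** *For every prime $p$ there are an effective $\mathbb R$-divisor $\Delta$ on the spectrum of $R=\mathbb F_p[[x,u,v]]$ and a nonzero $f\in R$ such that the $F$-jumping numbers of $\tau(R;\Delta,f^t)$ have a limit point.*

## 2. Conventions

We write $q=p^e$. We regard a map $F^e_*M\to N$ as a $p^{-e}$-linear map $M\to N$, and extend such maps to function fields without comment. Put
$$\mathcal C_e=\operatorname{Hom}_R\big(F^e_*R(\lceil(q-1)\Delta\rceil),R\big).$$
By definition, $\tau_t$ is the smallest nonzero ideal $I$ with $\phi(\mathfrak a^{\lceil t(q-1)\rceil}I)\subseteq I$ for all $e\ge0$ and $\phi\in\mathcal C_e$.

We use the following standard facts [S1, §2 and Lemma 3.1], [S2, Proposition 3.23]. The test ideal decreases as $t$ or $\Delta$ increases, and it commutes with localization. It equals $R$ if $R$ is regular, $\Delta=0$ and $\mathfrak a=R$. One has $\tau(R;\Delta,f^t)=\tau(R;\Delta+t\operatorname{div}f)$. For every nonzero $c\in\tau_t$,
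$$\tau_t=\sum_{e\ge0}\ \sum_{\phi\in\mathcal C_e}\phi\big(c\,\mathfrak a^{\lceil t(q-1)\rceil}\big).\tag{1}$$

The family $\tau_t$ is right continuous. Indeed, take nonzero $c\in\tau_{t+1}$ and $a\in\mathfrak a$, and apply (1) to $ca$. Finitely many $e$ suffice. For these $e$ and small $\varepsilon>0$ we have $a\,\mathfrak a^{\lceil t(q-1)\rceil}\subseteq\mathfrak a^{\lceil(t+\varepsilon)(q-1)\rceil}$, so $\tau_t=\tau_{t+\varepsilon}$.

Consequently, *$J$ is exactly the set of points at which $t\mapsto\tau_t$ is not locally constant.*

## 3. Proof of Theorem A

Let $k$ be the ground field, $L=\operatorname{Frac}R$ and $D=-(K_X+\Delta)$. The Frobenius trace $F_*R(K_X)\to R(K_X)$ extends to a $p^{-1}$-linear map $\Theta:L\to L$. By duality,
$$\mathcal C_e=\{\,s\mapsto\Theta^e(hs)\ :\ h\in R(\lfloor(q-1)D\rfloor)\,\}.\tag{2}$$

The first lemma is a form of the contraction argument of [An], [BMS1] and [Bl].

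**Lemma 3.1.** *Let $S\subset L$ be finite and let $N\ge1$ be an integer. There is a finite-dimensional $k$-subspace of $L$ containing all elements $\Theta^e(\lambda g_1\cdots g_n)$ with $e\ge0$, $\lambda\in k$, $g_i\in S$ and $n\le Np^e$.*

*Proof.* Let $\bar X$ be a normal projective model of $L/k$. Since $k$ is $F$-finite, $\Theta(F_*\mathcal O_{\bar X})$ is a coherent subsheaf of the constant sheaf $L$. Choose an effective Cartier divisor $H$ such that $\mathcal O(H)$ contains this subsheaf and $S\subset H^0(\mathcal O(H))$.

Put $\Lambda_m=H^0(\mathcal O(mH))$. By $p^{-1}$-linearity, $\Theta(\Lambda_m)\subseteq\Lambda_{\lceil m/p\rceil+1}$. Hence $\Theta(\Lambda_{Np^e+2})\subseteq\Lambda_{Np^{e-1}+2}$ for $e\ge1$. So $\Lambda_{N+2}$ works. ∎

**Lemma 3.2.** *Every point of $X\setminus Z$ has a neighbourhood $\operatorname{Spec}R_g$, with $g\in R$, for which there are a finite set $S\subset L^\times$ and an integer $N$ with the following property. For each $m\ge0$, the $R_g$-module $R(\lfloor mD\rfloor)_g$ is generated by elements that lie in $R(\lfloor mD\rfloor)$ and are products of at most $N(m+1)$ elements of $S$.*

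*Proof.* We first ignore the requirement that the generators lie in $R(\lfloor mD\rfloor)$. In case (b), take $S$ to be a set of homogeneous algebra generators.

In case (a), choose $g$ so that $D=\sum r_i\operatorname{div}f_i$ on $\operatorname{Spec}R_g$, with $r_i\in\mathbb R$ and $f_i\in L^\times$. On this open set the integral divisors
$$E_m=\lfloor mD\rfloor-\sum\lfloor mr_i\rfloor\operatorname{div}f_i$$
have bounded coefficients and are supported on a fixed divisor. So only finitely many of them occur. Let $S$ consist of the $f_i^{\pm1}$ and generators of the modules $R_g(E_m)$.

Now let $h$ be one of the resulting generators of $R(\lfloor mD\rfloor)_g$. The divisor $\operatorname{div}h+\lfloor mD\rfloor$ can have negative coefficients only along the finitely many components of $\operatorname{div}g$. These coefficients are at least $-N'(m+1)$, for an integer $N'$ independent of $h$ and $m$. Replace $h$ by $g^{N'(m+1)}h$, add $g$ to $S$, and enlarge $N$. ∎

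For $\mathbb Q$-divisors on varieties, the next statement follows from [GS, Proposition 4.1]. Compare also [HU, Theorem 4.1].

**Proposition 3.3.** *Fix $t_{\max}>0$. There is a finite-dimensional $k$-subspace $\Lambda\subset L$ such that, for all $t\in[0,t_{\max}]$, the set $\tau_t\cap\Lambda$ generates $\tau_t$ at every point of $X\setminus Z$.*

*Proof.* By quasi-compactness it suffices to treat one open set $\operatorname{Spec}R_g$ from Lemma 3.2. Write $R$ as a localization of a subring $k[x_1,\dots,x_n]$. Then $F^e_*R$ is generated over $R$ by the elements $\lambda x^\alpha$ with $\lambda\in k$ and $0\le\alpha_i<q$. Fix $0\ne c\in\tau_{t_{\max}}$ and a finite set of generators of $\mathfrak a$.

By (1) and (2), $(\tau_t)_g$ is generated by the elements
$$\Theta^e(\lambda x^\alpha c\,a\,h),\qquad e\ge0,$$
where $a$ is a product of $\lceil t(q-1)\rceil$ generators of $\mathfrak a$, and $h$ is a generator from Lemma 3.2 with $m=q-1$. These elements lie in $\tau_t$ itself, because $h\in R(\lfloor(q-1)D\rfloor)$.

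Each $x^\alpha cah$ is a product of at most $(n+1+\lceil t_{\max}\rceil+N)q$ elements of a fixed finite set. Now apply Lemma 3.1. ∎

The last lemma is a version of the classical relation between descending chains and Krull dimension [Ba].

**Lemma 3.4.** *Let $M$ be a finite module over a Noetherian ring, with $\dim\operatorname{Supp}M\le z$. Let $(M_t)_{t\in\mathbb R}$ be a decreasing family of submodules, and let $\Sigma$ be the set of points where it is not locally constant. Then $\Sigma^{(z)}$ is finite.*

*Proof.* Put $\ell(t)=\sum_{\mathfrak p}\operatorname{length}(M_t)_{\mathfrak p}$, summed over the minimal primes of $\operatorname{Supp}M$. This function is monotone, bounded and integer valued. So it is locally constant outside a finite set $\Sigma_0$. If $z=0$, then $\Sigma\subseteq\Sigma_0$.

Let $z>0$ and $t\notin\Sigma_0$. Choose $a<t<b$ with $\ell(a)=\ell(b)$. Then $\dim\operatorname{Supp}(M_a/M_b)\le z-1$. Apply induction to the family $M_s/M_b$ for $s\in[a,b]$, extended constantly to $\mathbb R$. It shows that $\Sigma^{(z-1)}\cap(a,b)$ is finite, so $t\notin\Sigma^{(z)}$. Thus $\Sigma^{(z)}\subseteq\Sigma_0$. ∎

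*Proof of Theorem A.* Fix $t_{\max}$ and take $\Lambda$ from Proposition 3.3. Since $\Lambda$ is finite-dimensional, $[0,t_{\max}]$ is a finite union of intervals $I$ on each of which $\tau_t\cap\Lambda$ is constant. For such an $I$, put
$$\mathfrak b=\bigcap_{t\in I}\tau_t,\qquad\mathfrak c=\sum_{t\in I}\tau_t.$$
The ideal $\mathfrak b$ contains the common subspace $\tau_t\cap\Lambda$, so $\mathfrak b=\mathfrak c$ outside $Z$. Also $\tau_{t_{\max}}\subseteq\mathfrak b\subseteq\mathfrak c\subseteq\tau_0$, so $\mathfrak b=\mathfrak c$ outside $V(\mathfrak a)$. Hence $\dim\operatorname{Supp}(\mathfrak c/\mathfrak b)\le z$.

Apply Lemma 3.4 to the family $\tau_t/\mathfrak b$, extended by $\mathfrak c/\mathfrak b$ to the left of $I$ and by $0$ to the right. It shows that $J^{(z)}$ meets the interior of $I$ in a finite set. As there are finitely many $I$, the set $J^{(z)}\cap[0,t_{\max}]$ is finite. ∎

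## 4. Proof of Theorem B

Families of degree zero line bundles on curves also underlie the characteristic zero examples in [Le] and [HU]. We use a property special to characteristic $p$: the $q$-th power of a non-torsion family can be trivial to order $q^2$ along a fibre. The residue theorem turns this into high vanishing of a graded piece of the test ideal.

### 4.1. A family of line bundles

Fix a power $r\ge3$ of $p$. Let $B$ be the affine Hermitian curve $y^r+y=x^{r+1}$. Its closure $C\subset\mathbb P^2_k$ is smooth of degree $r+1$. Put
$$o=(0,0),\qquad\kappa=\deg K_C=(r-2)(r+1)>0.$$
The line $y=0$ cuts out $(r+1)o$, so $K_C\sim\kappa\,o$. The function $x$ is an étale coordinate on $B$ and a uniformizer at $o$.

Let $Y=C\times B$, and let $G\cong B$ be the graph of the inclusion $B\to C$. The divisor $G$ is ample, since it has degree one on the fibres over the affine base $B$. The form $dx$ on $B$ identifies $\omega_Y$ with $\omega_{Y/B}$. Put
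$$P=\mathcal O_Y(\kappa G)\otimes\omega_Y^{-1}\cong\mathcal O_Y\big(\kappa(G-\{o\}\times B)\big).$$

**Lemma 4.1.** *The restriction of $P$ to the generic fibre of $Y\to B$ is non-torsion. If $q$ is a power of $r$, then $P^q$ is trivial on $C\times\operatorname{Spec}\mathcal O_{B,o}/(x^{q^2})$.*

*Proof.* Let $\alpha:B\to\operatorname{Pic}^0(C)$ be the map $Q\mapsto[Q-o]$. Then $P$ is classified by $\kappa\alpha$. The map $\alpha$ is nonconstant, and multiplication by a nonzero integer is finite. This proves the first claim.

Let $\Phi:B\to B$ be the $k$-morphism $(a,b)\mapsto(a^{r^2},b^{r^2})$. For $Q=(a,b)\in B(k)$, substituting $y=a^rx-b^r$ gives
$$x^{r+1}-y^r-y=(x-a)^r(x-a^{r^2}).$$
So this line cuts out $rQ+\Phi(Q)$, which is therefore linearly equivalent to $(r+1)o$. As $B$ is reduced, $r\alpha=-\alpha\circ\Phi$ as morphisms.

For $q=r^j$ we obtain $q\alpha=(-1)^j\alpha\circ\Phi^j$. The map $\Phi^j$ fixes $o$ and pulls $x$ back to $x^{q^2}$. Hence $q\alpha$ vanishes on $\operatorname{Spec}\mathcal O_{B,o}/(x^{q^2})$. Since this scheme is local, the second claim follows. ∎

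### 4.2. The residue estimate

For an integer $m\le q$, duality gives
$$\mathcal H_e(m):=\operatorname{Hom}\big(F^e_*\mathcal O_Y(-(q\kappa+m)G),\mathcal O_Y\big)=H^0\big(Y,\omega_Y\otimes P^q(mG)\big).$$

Near $G$ we use the étale coordinates $x$ and $\gamma=x'-x$, where $x$ comes from the factor $B$ and $x'$ is the same function on the factor $C$. Thus $\gamma$ is a local equation of $G$. Define
$$\rho:H^0(Y,\mathcal O((\kappa+1)G))\to\mathcal O_{B,o},\qquad\rho(s)=(\gamma^{\kappa+1}s)|_G.$$

Let $\Psi_e$ be the $p^{-e}$-linear map sending $(x\gamma)^{q-1}$ to $1$ and the other monomials $x^i\gamma^j$ with $0\le i,j<q$ to $0$. Let $\bar\Psi_e$ be the analogous map on $B$ for the coordinate $x$. Near $G$, an element $\psi\in\mathcal H_e(m)$ has the form $\psi(s)=\Psi_e(h\gamma^{-q\kappa-m}s)$. Here $h$ is the corresponding section of $\omega_Y\otimes P^q(mG)$, written in a local trivialization. Hence
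$$\gamma^{\kappa+1}\psi(1)=\Psi_e(h\gamma^{q-m}).\tag{3}$$
Since $m\le q$ and $\psi(1)$ is regular away from $G$, the function $\psi(1)$ lies in the domain of $\rho$. Define
$$\nu_e(m)=\min\{\operatorname{ord}_o\rho(\psi(1)):\psi\in\mathcal H_e(m)\}\in\mathbb N\cup\{\infty\}.$$

**Lemma 4.2.**

1. *$\nu_e(m)$ is nonincreasing in $m$, and $\nu_e(m)=\infty$ for $m\le0$.*
2. *$\nu_e(m)\le\nu_{e+1}(pm)$.*
3. *$\nu_e(1)<\infty$ for every $e$.*
4. *$\nu_e(1)\ge q$ if $q$ is a power of $r$.*

*Proof.* (1) The spaces $\mathcal H_e(m)$ increase with $m$. For $m\le0$, the right side of (3) is divisible by $\gamma$.

(2) If $\psi\in\mathcal H_{e+1}(pm)$, then $s\mapsto\psi(s^p)$ belongs to $\mathcal H_e(m)$ and has the same value at $1$.

For the last two parts, equation (3) with $m=1$ gives
$$\rho(\psi(1))=\bar\Psi_e(h|_G).$$

(3) On the generic fibre, $P^q$ is nontrivial of degree zero, so $H^1(\omega\otimes P^q)=0$ there. Thus some section of $\omega\otimes P^q(G)$ on the generic fibre does not vanish at $G$. Clearing denominators from $B$ gives a section on $Y$ with $h|_G\ne0$. After multiplying by a power of $x$, we have $\operatorname{ord}_o(h|_G)\equiv-1\pmod q$. Then $\bar\Psi_e(h|_G)\ne0$.

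(4) Put $A=\mathcal O_{B,o}/(x^{q^2})$. Let $\omega$ be the relative canonical sheaf of $C_A=C\times\operatorname{Spec}A$, and let $G_A$ be the restriction of $G$. By Lemma 4.1, a section of $\omega_Y\otimes P^q(G)$ restricts to a section of $\omega(G_A)$. Consider the exact sequence
$$H^0(\omega(G_A))\to H^0(\omega(G_A)|_{G_A})\to H^1(\omega)\to H^1(\omega(G_A)).$$
The last term is zero by base change and Nakayama's lemma, since $H^1(C,\omega_C(o))=0$. The middle map is therefore a surjection between free $A$-modules of rank one, hence an isomorphism. So the first map is zero.

It follows that $h|_G\in(x^{q^2})$ in $\mathcal O_{B,o}$, and so $\bar\Psi_e(h|_G)\in(x^q)$. ∎

For $b\in\mathbb N$, put $\delta_e(b)=\max\{m\le q:\nu_e(m)>b\}$. By part 1, $0\le\delta_e(b)\le q$, and for $m\le q$ we have
$$\nu_e(m)\le b\iff m>\delta_e(b).\tag{4}$$
By part 2, $\delta_e(b)/p^e$ is nondecreasing in $e$. By part 4, it is positive for some $e$. Therefore
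$$\epsilon(b):=\lim_{e\to\infty}\delta_e(b)/p^e\quad\text{exists and is positive.}\tag{5}$$

### 4.3. The ring

Let $\mathbf Y=Y^z$, and let $G_i$ be the pullback of $G$ from the $i$-th factor. For $u\in\mathbb Z^z$ write $uG=\sum u_iG_i$. Put $\mathbf 1=(1,\dots,1)$ and $v_j=\mathbf 1+\mathbf e_j$, where $\mathbf e_j$ is the $j$-th standard basis vector.

The vectors $v_1,\dots,v_z$ span a simplicial cone $\sigma$ with $\mathbf 1$ in its interior. Every nonzero $u\in\sigma\cap\mathbb Z^z$ has positive coordinates, so $uG$ is ample. Define
$$R=\bigoplus_{u\in\sigma\cap\mathbb Z^z}H^0(\mathbf Y,\mathcal O(uG))\,T^u\ \subset\ k(\mathbf Y)[T_1^{\pm1},\dots,T_z^{\pm1}],\qquad\mathfrak a=(T^{v_1},\dots,T^{v_z}).$$
For $z=1$, this is the section ring of the ample divisor $G$, and $\mathfrak a=(T^2)$. In general, by the Künneth formula, $R$ is the part of the $z$-th tensor power of that section ring with degrees in $\sigma$. So $R$ is finitely generated over $k$, by Gordan's lemma.

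Let
$$W=\mathbf{Spec}_{\mathbf Y}\bigoplus_{u\in\sigma\cap\mathbb Z^z}\mathcal O(uG)T^u.$$
Locally over $\mathbf Y$, this is the product of a smooth variety and a simplicial affine toric variety. So $W$ is normal and $\mathbb Q$-Gorenstein, and $R=\Gamma(W,\mathcal O_W)$ is a normal domain.

Let $0\ne sT^u\in R$ with $u\ne0$. The section $s$ of the ample bundle $\mathcal O(uG)$ has affine nonvanishing locus in $\mathbf Y$. The nonvanishing locus of $sT^u$ in $W$ is a principal open subset of the preimage of that locus. It is therefore affine, and so equals $\operatorname{Spec}R[(sT^u)^{-1}]$.

Thus $W\to X=\operatorname{Spec}R$ is an isomorphism over the complement of $V(R_+)=B^z$, where $R_+=\bigoplus_{u\neq0}R_u$. This proves the first assertion of Theorem B. Since a multiple of $\mathbf 1G$ is base point free, it also identifies the open torus bundle
$$W^\circ=\mathbf{Spec}_{\mathbf Y}\bigoplus_{u\in\mathbb Z^z}\mathcal O(uG)T^u\subset W$$
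with an open subset of $X$.

The ring $R[T^{-\mathbf 1}]$ is a Laurent polynomial ring over the coordinate ring of the smooth affine variety $\mathbf Y\setminus\bigcup G_i$. It is regular, and $\mathfrak a$ becomes the unit ideal in it. Hence, for each $t$, the ideal $\tau_t=\tau(R;\mathfrak a^t)$ satisfies
$$T^{c\mathbf 1}\in\tau_t\quad\text{for all integers }c\gg0.\tag{6}$$

For $w\in\mathbb Z^z$ and $\psi\in\operatorname{Hom}(F^e_*\mathcal O_{\mathbf Y}(-wG),\mathcal O_{\mathbf Y})$, define
$$\phi_{w,\psi}(sT^u)=\begin{cases}\psi(s)\,T^{(u+w)/q}&\text{if }u+w\in q\mathbb Z^z,\\0&\text{otherwise.}\end{cases}$$

**Lemma 4.3.** *If $w\in\sigma$, then $\phi_{w,\psi}\in\operatorname{Hom}_R(F^e_*R,R)$. Conversely, every homogeneous element of the graded module $\operatorname{Hom}_R(F^e_*R,R)$ equals $\phi_{w,\psi}$ for some $w\in\mathbb Z^z$ and some $\psi$.*

*Proof.* If $u+w=qv$, then $\psi$ maps $\mathcal O(uG)$ into $\mathcal O(vG)$. If moreover $u,w\in\sigma$, then $v\in\sigma$. This proves the first claim.

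A homogeneous $\phi$ sends degree $u$ to degree $(u+w)/q$ for some fixed $w\in\mathbb Z^z$. Define $\psi(s)=\phi(sT^{-w})$ for $s\in k(\mathbf Y)$. Since $W^\circ$ is open in $X$, the map $\phi$ preserves $\mathcal O_{W^\circ}$. So $\psi$ maps $\mathcal O(-wG)$ into $\mathcal O_{\mathbf Y}$. By $p^{-e}$-linearity, $\phi=\phi_{w,\psi}$. ∎

### 4.4. The jumping numbers

Put $n=(\kappa+1)\mathbf 1$. Let $O$ be the local ring of $B^z$ at $(o,\dots,o)$, with regular parameters $x_1,\dots,x_z$. The tensor power of $\rho$ gives a map $\boldsymbol\rho:R_n\to O$. Let $I(t)\subseteq O$ be the ideal generated by $\boldsymbol\rho(\tau_t\cap R_n)$.

Fix $t$, and fix $c\ge1$ as in (6). Call a pair $(e,m)$, with $m\in\mathbb Z^z$, *admissible* if
$$m=(q-c)\mathbf 1-\sum_jl_jv_j\quad\text{for some }l_j\in\mathbb N\text{ with }\sum_jl_j=\lceil t(q-1)\rceil.$$
Then $m_i\le q-c$ for all $i$. Put $M(e,m)=\prod_ix_i^{\nu_e(m_i)}$, with the convention $x_i^\infty=0$. We claim that
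$$\big(M(e,m):(e,m)\text{ admissible},\ q\kappa\mathbf 1+m\in\sigma\big)\ \subseteq\ I(t)\ \subseteq\ \big(M(e,m):(e,m)\text{ admissible}\big).\tag{7}$$

Indeed, by (1) and Lemma 4.3, $\tau_t$ is additively generated by the homogeneous elements $\phi_{w,\psi}(T^{c\mathbf 1+\sum l_jv_j})$, where $\phi_{w,\psi}$ preserves $R$ and the $l_j$ are as above. A nonzero such element has degree $n$ exactly when $w=q\kappa\mathbf 1+m$. It then equals $\psi(1)T^n$.

For this $w$, the Künneth formula shows that the group of all $\psi$ is generated by the products $\psi_1\boxtimes\dots\boxtimes\psi_z$ with $\psi_i\in\mathcal H_e(m_i)$. For such a product, $\boldsymbol\rho(\psi(1)T^n)=\prod_i\rho(\psi_i(1))$, with the $i$-th factor pulled back from the $i$-th copy of $B$. So, as $\psi$ varies, these values generate the ideal $(M(e,m))$. If $w\in\sigma$, then every $\psi$ occurs, by Lemma 4.3. This proves (7).

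For $\beta\in\mathbb N^z$, put
$$t(\beta)=\frac{z-\sum_i\epsilon(\beta_i)}{z+1}.$$

**Step 1: if $x^\beta\in I(t)$, then $t\le t(\beta)$.**

A monomial in regular parameters lies in a monomial ideal only if it is divisible by one of the generators. So by (7) and (4), for every large $c$ there is an admissible $(e,m)$ with $m_i>\delta_e(\beta_i)\ge0$ for all $i$. In particular $q>c$. Summing over $i$ gives
$$\sum_i\delta_e(\beta_i)<\sum_im_i\le zq-(z+1)t(q-1).$$
Divide by $q$ and let $c\to\infty$. Then $e\to\infty$, and (5) gives the claim.

**Step 2: producing monomials in $I(t)$.**

Fix $0<\eta_0<1/(z+1)$ so small that $\kappa\mathbf 1+[0,\eta_0]^z$ lies in the interior of $\sigma$. Let $\eta\in(0,\eta_0)^z$ and $t=(z-\sum\eta_i)/(z+1)$. We show:

- (i) $I(t)$ contains some monomial $x^\beta$;
- (ii) $I(t)$ contains every $x^\beta$ such that $\epsilon(\beta_i)<\eta_i$ for all $i$.

The numbers $t_j=1-t-\eta_j$ are positive, and satisfy $\sum t_j=t$ and $\sum t_jv_j=\mathbf 1-\eta$. Keep $c$ fixed. For each $e$, choose $l_j\in\mathbb N$ with sum $\lceil t(q-1)\rceil$, in such a way that $l_j/q\to t_j$. The resulting admissible pairs satisfy $m/q\to\eta$.

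For $e\gg0$ we therefore have $q\kappa\mathbf 1+m\in\sigma$ and $m_i\ge1$ for all $i$. Then $M(e,m)\in I(t)$ by (7), and $M(e,m)\ne0$ by parts 1 and 3 of Lemma 4.2. This proves (i).

In the situation of (ii), we also have $m_i>\delta_e(\beta_i)$ for $e\gg0$. By (4), $M(e,m)$ divides $x^\beta$. This proves (ii).

**Step 3: conclusion.**

By (i) and Step 1, for every $\eta\in(0,\eta_0)^z$ there is a $\beta$ with $\sum\epsilon(\beta_i)\le\sum\eta_i$. All the numbers $\epsilon(b)$ are positive by (5). Hence $0$ is a limit point of
$$E=\{\epsilon(b):b\in\mathbb N\}\cap(0,\eta_0).$$

Suppose that $\epsilon(\beta_i)\in E$ for all $i$. By (ii) and monotonicity, $x^\beta\in I(t)$ for $t<t(\beta)$. By Step 1, $x^\beta\notin I(t)$ for $t>t(\beta)$. So $\tau_t$ is not locally constant at $t(\beta)$, which means $t(\beta)\in J$. This is the case $j=0$ of the inclusion
$$\Big\{\frac{z-\epsilon_1-\dots-\epsilon_{z-j}}{z+1}\ :\ \epsilon_i\in E\Big\}\subseteq J^{(j)},\qquad0\le j\le z.$$
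The other cases follow by induction on $j$, letting the last $\epsilon_i$ tend to $0$ within $E$. The case $j=z$ completes the proof of Theorem B. ∎

**Remark 4.4.** Let $z=1$. Then $\pi:W\to Y$ is a line bundle, and $W\to X$ is a resolution contracting the zero section $W_0$ onto $B$. We have $W_0\sim-\pi^*G$ and $K_W\sim\pi^*(K_Y+G)$. Hence
$$\mathcal O_W(K_W+(\kappa+1)W_0)\cong\pi^*P^{-1},$$
which has degree zero on every contracted curve. So $X$ is numerically Gorenstein.

Since gauge boundedness implies discreteness [Bl, §4], Theorem B also shows that the full Cartier algebra of this threefold is not gauge bounded.

## 5. Proof of Theorem C

Let $R=\mathbb F_p[[x,u,v]]$. The divisor $\Delta$ will be supported on five hypersurfaces defined by linear forms in $u,v$. One coefficient of these forms is a power series that is very well approximated by powers of $1+x$.

Define $n_1=0$ and $n_{j+1}=j+\sum_{i\le j}(n_i+2)$. Put
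$$Q_j=p^{n_j+1},\qquad q_j=pQ_j,\qquad s_j=q_1\cdots q_j,\qquad a_j=\sum_{i\le j}p^{n_i}.$$
Then $0<a_j<Q_j$ and $p^{n_{j+1}}=p^js_j$. In $\mathbb F_p[[x]]$, put
$$\lambda=1+x,\qquad\xi=\prod_{i\ge1}\big(1+x^{p^{n_i}}\big),\qquad h_j=\lambda^{a_j}-\xi.$$
Since $\lambda^{a_j}$ is the product of the first $j$ factors of $\xi$,
$$\operatorname{ord}_xh_j=p^js_j.\tag{8}$$

Define
$$f=uv(u+v)(\lambda u+v)(u-\xi v),$$
$$F_j=(uv)^{q_j-Q_j-1}(u+v)^{2Q_j-1-a_j}(\lambda u+v)^{a_j}(u-\xi v).$$
All exponents in $F_j$ are positive, and $F_j$ is a form of degree $2q_j-2$ in $u,v$. We can write
$$F_j=(uv)^{q_j-Q_j-1}(u^{Q_j}+v^{Q_j})\,g_j,\qquad g_j=(u+v)^{Q_j-1-a_j}(\lambda u+v)^{a_j}(u-\xi v),$$
where $g_j$ is a form of degree $Q_j$. So the coefficient of $(uv)^{q_j-1}$ in $F_j$ is $g_j(1,0)+g_j(0,1)=h_j$. Every other monomial of degree $2q_j-2$ lies in $(u^{q_j},v^{q_j})$. Thus
$$F_j\equiv h_j\,(uv)^{q_j-1}\pmod{(u^{q_j},v^{q_j})}.$$

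Put $H_0=c_0=1$, $H_j=H_{j-1}^{q_j}F_j$ and $c_j=c_{j-1}^{q_j}h_j$. Induction on $j$ and (8) give
$$H_j\equiv c_j\,(uv)^{s_j-1}\pmod{(u^{s_j},v^{s_j})},\qquad p^js_j\le\operatorname{ord}_xc_j<\infty.\tag{9}$$

Let
$$\Delta_j=\frac1{s_j}\operatorname{div}H_j=\sum_{i\le j}\frac1{s_i}\operatorname{div}F_i.$$
Since $R$ is regular and $s_j$ is a power of $p$, the ideal $\tau(R;\Delta_j)=\tau(R;H_j^{1/s_j})$ is the smallest ideal $I$ with $H_j\in I^{[s_j]}$ [BMS2, Lemma 2.1]. By (9),
$$\tau(R;\Delta_j)\not\subseteq(u,v),\qquad\tau(R;\Delta_j)\subseteq(u,v,x^{p^j}).\tag{10}$$

The exponents in $F_i$ are at most $2q_i$, and $\sum q_i/s_i$ converges. So the $\Delta_j$ increase to an $\mathbb R$-divisor $\Delta_\infty$ supported on $\operatorname{div}f$. Since $f$ divides every $F_i$,
$$\Delta_\infty\ge\frac1{s_1}\operatorname{div}f,\qquad\Delta_\infty-\Delta_j\ge\frac1{s_{j+1}}\operatorname{div}f.$$
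Put $t_0=1/s_1$ and $\Delta=\Delta_\infty-t_0\operatorname{div}f\ge0$. Then
$$\tau_t:=\tau(R;\Delta,f^t)=\tau\big(R;\Delta_\infty-(t_0-t)\operatorname{div}f\big).$$

If $t<t_0$, the divisor on the right is at most $\Delta_j$ for $j\gg0$. So $\tau_t\not\subseteq(u,v)$ by (10). If $t\ge t_0-1/s_{j+1}$, that divisor is at least $\Delta_j$. So $\tau_t\subseteq(u,v,x^{p^j})$.

Thus the images of the ideals $\tau_t$, for $t<t_0$, in $R/(u,v)=\mathbb F_p[[x]]$ form a decreasing family of nonzero ideals with zero intersection. The family $\tau_t$ is therefore nonconstant on every interval $(t_0-\varepsilon,t_0)$. Each such interval contains an $F$-jumping number, so $t_0$ is a limit point of $J$. ∎
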